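\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\Near}{\mathrm{Near}}
\newcommand{\Good}{\mathrm{Good}}
\newcommand{\Arm}{\mathrm{Arm}}
\newcommand{\gh}{\mathsf{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\Ex}{\mathbf{E}}

\title{Supercritical sharpness for the loop $O(1)$ model in three and more dimensions}
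\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the clusters of the loop $O(1)$ model, or random even subgraph, with edge weight $x$ on $\Z^d$ for $d\ge3$.
Let $x_c$ be the weight that corresponds to the Ising critical point.
Using the grand model, which couples even subgraphs with the random cluster model, we show:
\begin{enumerate}
\item there is an infinite cluster if and only if $x>x_c$, which proves a conjecture of Hansen, Kj\ae r and Klausen;
\item for $x_c<x<1/x_c$, large clusters are locally unique up to an exponentially small error, uniformly in the boundary condition, and the radius of a finite cluster has an exponential tail.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

The loop $O(1)$ model is the probability distribution behind the high-temperature expansion of the Ising model.
Let $G=(V,E)$ be a finite graph, and for $F\subseteq E$ let $\odd(F)$ be the set of vertices of odd degree in $F$.
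Given an edge weight $x>0$ and a set $A\subseteq V$ of \emph{sources}, the model is
\[
\ell_G^A(\eta)\ \propto\ x^{|\eta|}\,\mathbb{I}[\odd(\eta)=A],\qquad \eta\subseteq E,
\]
provided that some $\eta$ satisfies the constraint.
For $A=\varnothing$ this is Bernoulli percolation conditioned on all degrees being even, also called \emph{Eulerian percolation}.
We write $\ell_x$ for any weak limit on $\Z^d$ of the sourceless measures on the tori $(\Z/2n\Z)^d$.
The weight $x=\tanh\beta$ corresponds to the Ising model at inverse temperature $\beta$, and we put $x_c=\tanh\beta_c$.

The random cluster representation of the Ising model percolates exactly when $\beta>\beta_c$, and its supercritical phase is well understood \cite{Pis96,Bod05,DGR20}.
Much less is known about the loop $O(1)$ model, which is a sparser subgraph of it \cite{GJ09}.
The usual tools are missing: the model lacks positive association and is not stochastically monotone in $x$ in general \cite{Kla22}, and no edge can be changed on its own.
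On $\Z^2$, planar duality identifies the threshold \cite{GMM18}.

For $d\ge3$, Hansen, Kj\ae r and Klausen \cite{HKK} proved percolation for $x$ close to $1$.
For all $x\in(x_c,1]$ they showed that the origin is connected to distance $n$ with probability at least $c/n$, and they conjectured that there is an infinite cluster in this whole range.
Their conjecture strengthens a question of Duminil-Copin about random currents \cite{DC16}.
More recently, Hansen and Klausen \cite{HK26} proved uniqueness and mixing of the supercritical Gibbs measure.
Gunaratnam, Panagiotis, Panis and Severo \cite{GPPS26} proved supercritical sharpness for the double random current, a denser model that is known to percolate above $\beta_c$.
Neither result gives an infinite cluster in the loop $O(1)$ model.

Our first result locates the threshold, among all edge weights.

\begin{theorem}\label{thm:threshold}
Let $d\ge3$ and $x>0$. If $x\le x_c$, then $\ell_x$-almost surely all clusters are finite. If $x>x_c$, then $\ell_x$-almost surely there is an infinite cluster.
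\end{theorem}

Our second result describes the supercritical phase.
Let $\La_n(z)=\{y\in\Z^d:\|y-z\|_\infty\le n\}$ and $\La_n=\La_n(0)$.
The \emph{local uniqueness} event $\cU_n(z)$ requires that
\begin{itemize}
\item $\La_{n/2}(z)$ contains an open path of diameter at least $n/2$; and
\item any two open paths in $\La_n(z)$ of diameter at least $n/10$ are connected inside $\La_{2n}(z)$.
\end{itemize}
Call $(G,A)$ \emph{admissible on} $S\subseteq\Z^d$ if $G$ is a finite subgraph of $\Z^d$ containing every edge with an endpoint in $S$, the set $A$ avoids $S$, and $\ell_G^A$ is defined.

\begin{theorem}\label{thm:sharp}
Let $d\ge3$ and $x_c<x<1/x_c$. There are $c,C>0$ such that for all $n\ge1$ and all $(G,A)$ admissible on $\La_{3n}$,
\[
\ell_G^A\big(\cU_n(0)\big)\ge1-Ce^{-cn}.
\]
The same bound holds for $\ell_x$. Moreover, $\ell_x$-almost surely there is exactly one infinite cluster, and the cluster $\mathcal C$ of the origin satisfies
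\[
\ell_x(n\le\operatorname{diam}\mathcal C<\infty)\le Ce^{-cn},\qquad
\ell_x(n\le|\mathcal C|<\infty)\le Ce^{-cn^{(d-1)/d}}.
\]
\end{theorem}

In dimension three, the frustrated plaquettes of $\Z_2$ lattice gauge theory at coupling $J$ form a loop $O(1)$ model on the dual lattice with $x=e^{-2J}$ \cite{Weg71}.
The theorems therefore say that its vortex lines start to percolate exactly at the dual of the Ising critical point.
Local uniqueness also survives the addition of any independent set of edges, so it passes to the denser representations (Remark~\ref{rem:union}).

Our starting point is the \emph{grand model} of Feng, Guo and Wang \cite{FGW23}, which builds on the coupling of Grimmett and Janson \cite{GJ09}.
It is one distribution with three states per edge, whose two projections are the subgraph model and the random cluster model.
In \cite{FGW23} it is used to carry mixing estimates from the first projection to the second.
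We go in the opposite direction.
Section~\ref{sec:grand} transfers the geometry of the supercritical random cluster model to the loop $O(1)$ model, and obtains a finite-range approximation that holds uniformly in the sources.

The grand model has a symmetry: the even subgraph can be toggled along any cycle of the random cluster configuration.
This is how the bound $c/n$ is proved in \cite{HKK}.
The symmetry alone cannot give percolation, since it also holds on the hexagonal lattice, where no $x\le1$ percolates \cite{HKK}.
We need a second enlargement of the model, which supplies the missing monotonicity.
The edges of $\Z^d$ split into unit cubes, and for $d\ge3$ a cube can be connected internally whatever parities are prescribed at its corners.
Hence the clusters of $\ell_x$ are those of a sparser even subgraph together with an independent sprinkling of cubes (Section~\ref{sec:monotone}).

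We then spend the sprinkling in stages.
The decision tree method of \cite{DRT19a} raises the one-arm probability from a polynomial bound to $n^{-o(1)}$.
It does not give percolation here, because comparing influences with pivotal cubes loses a factor $n^{o(1)}$.
To get past this loss, we show that the growth rate of a cluster is bounded below by the size of a sumset.
Pl\"unnecke's inequality then forces every cluster of diameter $n$ to acquire volume $n^{d-o(1)}$ (Section~\ref{sec:growth}).
Finally we toggle a second time, along a cycle chosen to avoid the clusters of large volume.
This shows that no long path avoids these clusters, and leads to a finite-size criterion (Section~\ref{sec:unique}).

Several ingredients are adapted from earlier work.
Proposition~\ref{prop:approx} contains a version of the mixing theorem of \cite{HK26}; we include a proof because we need thin annuli and an explicit approximation.
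Lemma~\ref{lem:bridge} is modelled on the bridging lemma of \cite{DGRS23}.
Bounding contacts by counting clusters goes back to \cite{AKN87}, and merging ubiquitous clusters by sprinkling to \cite{BT17}.

Two natural questions remain.
We do not prove local uniqueness for $x\ge1/x_c$.
Also, our argument uses vertices of degree four or more, so it says nothing about lattices of degree three, where clusters are simple loops.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $d\ge3$. Distances and diameters are in the $\ell_\infty$ norm, and $N_r(S)=\bigcup_{z\in S}\La_r(z)$.
A \emph{box} is a product of intervals, and $\partial R$ is the set of vertices of a box $R$ with a neighbour outside it.
A \emph{$*$-path} is a sequence of vertices with steps of length one in this norm.

Edge sets are added modulo two, and $F$ is \emph{even} if $\odd(F)=\varnothing$.
We write $F[S]$ for the edges of $F$ with both endpoints in $S$, and $\cZ(F)$ for the space of finite even subsets of $F$.
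A random edge set has \emph{range $r$} if there are independent variables $(X_z)_{z\in\Z^d}$ such that, for every $v$, the states of the edges at $v$ are a function of $(X_z)_{z\in\La_r(v)}$.

The constants $c,C>0$ may change from line to line, and depend only on $d$, $x$ and the parameters declared fixed.
A quantity is \emph{negligible} if it is $O(n^{-K})$ for every $K$.

\subsection{The random cluster model}
For $0<x\le1$ let $p=2x/(1+x)$. The random cluster measure on a finite graph $G=(V,E)$ is
\[
\phi_G(\omega)\ \propto\ p^{|\omega|}(1-p)^{|E\setminus\omega|}\,2^{\kappa(\omega)},
\]
where $\kappa(\omega)$ is the number of clusters.
We write $\phi^0_R$ and $\phi^1_R$ for the free and wired measures on a box, and $\phi$ for the infinite-volume measure.
The critical point is $p_c=1-e^{-2\beta_c}$, so $p>p_c$ if and only if $x>x_c$.
We use the FKG inequality, the Markov property and the comparison of boundary conditions freely \cite{Gri06}.
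We also need two deep results.

\begin{theorem}[\cite{Bod05}; see also \cite{Sev}]\label{thm:bod}
For $p>p_c$ there are $L_0,c>0$ such that $\phi^0_S(0\conn u)\ge c$ for all $M\ge L_0$ and all $u\in S=[-L_0,L_0]^{d-2}\times[-M,M]^2$.
\end{theorem}

\begin{theorem}[{\cite[Corollary 1.4]{DGR20}}]\label{thm:dgr}
For $p>p_c$ there is $c>0$ such that $|\phi(\mathcal A\cap\mathcal B)-\phi(\mathcal A)\phi(\mathcal B)|\le e^{-cn}\phi(\mathcal A)\phi(\mathcal B)$ whenever $\mathcal A$ depends on the edges of $\La_n$ and $\mathcal B$ on the edges outside $\La_{2n}$.
\end{theorem}

Taking $\mathcal B$ to be the event that a shell is entirely open, or entirely closed, gives
$\phi^1_{\La_k}(e\in\omega)-\phi^0_{\La_k}(e\in\omega)\le Ce^{-ck}$ for each edge $e$ at the origin.

Give every edge an independent Poisson clock on $(-\infty,0]$ with uniform marks, and run the heat-bath dynamics from the past \cite{PW96}.
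This couples the measures on all finite graphs and with all boundary conditions monotonically; compare \cite{HS22}.
For $e=\{v,v+e_i\}$, let $\tilde\omega_k(e)$ be the state of $e$ in the sample from $\phi^0_{\La_k(v)}$.
It depends only on the clocks in $\La_k(v)$.
If $\omega$ is the sample on a box containing $\La_k(v)$, with any boundary condition, then $\omega(e)$ lies between the free and wired samples on $\La_k(v)$. Hence, for $p>p_c$,
\begin{equation}\label{eq:cftp}
\Pr[\omega(e)\ne\tilde\omega_k(e)]\le Ce^{-ck}.
\end{equation}

\subsection{Slabs and local uniqueness}
An \emph{$L$-slab} is an image of $[0,L]\times[-M,M]^{d-1}$, with $M\ge L$, under a symmetry of $\Z^d$.
Its \emph{core} is the image of $[0,L]\times[L-M,M-L]^{d-1}$.
A random edge set has the \emph{$(L,c_0)$-slab property in $D$} if, for every $L$-slab $S\subseteq D$ and all $u,v$ in its core,
\[
\Pr[u\conn v\text{ inside }S\mid\text{all edges not contained in }S]\ge c_0\quad\text{almost surely}.
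\]
The following is Pisztora's layering argument \cite{Pis96}.
We apply it to both projections of the grand model, and give the proof in Appendix~\ref{app:slab}.

\begin{lemma}\label{lem:slab}
The $(L,c_0)$-slab property in $\La_{2n}(z)$ implies $\Pr[\cU_n(z)]\ge1-Ce^{-cn}$, where $c,C$ depend only on $d,L,c_0$.
\end{lemma}

\subsection{Decision trees and sumsets}
Let $f$ be a $\{0,1\}$-valued function of finitely many independent variables $X_z$.
Let $\mathrm{Inf}_z(f)$ be the probability that resampling $X_z$ changes $f$.

\begin{theorem}[\cite{OSSS05}; see \cite{DRT19b} for general variables]\label{thm:osss}
If a decision tree computes $f$ and reads $X_z$ with probability $\delta_z$, then $\mathrm{Var}(f)\le\sum_z\delta_z\mathrm{Inf}_z(f)$.
\end{theorem}

For sets of vertices, $\pm$ denotes the Minkowski sum or difference.
The next lemma follows from Pl\"unnecke's inequality, and is proved in Appendix~\ref{app:comb}.

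\begin{lemma}\label{lem:sumset}
Let $\lambda$ be the vertex set of a path from $0$ to $\partial\La_m$, and let $Y\subset\Z^d$ be finite.
If $g$ is a uniformly random signed permutation of the coordinates, then
$\Ex|\lambda-gY|\ge c\,m^{1/2}|Y|^{1-1/(2d)}$.
\end{lemma}

\section{The grand model and a finite-range approximation}\label{sec:grand}

The main result of this section is the following.

\begin{proposition}\label{prop:approx}
Let $x_c<x<1/x_c$. For every $r\ge1$ there is a random edge set $\tilde\eta$ of range $r$ with the following property.
For every box $R$ and every $(G,A)$ admissible on $N_r(R)$, if $\eta\sim\ell_G^A$, then the laws of $\eta[R]$ and $\tilde\eta[R]$ are within total variation distance $C|R|e^{-cr}$.
\end{proposition}

Under $\ell_x$, conditioning on all edges outside a finite subgraph $G$ gives a measure $\ell_G^A$.
So the bound also holds for $\eta\sim\ell_x$, and $\ell_x$ is unique for these $x$.

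Every vertex of $\Z^d$ has even degree.
Thus complementation maps the model with weight $x$ to the model with weight $1/x$, and preserves admissibility.
It is therefore enough to treat $x_c<x\le1$, which we assume until the end of Section~\ref{sec:approxproof}.

\subsection{The grand model with sources}
A configuration of the grand model is a pair $\eta\subseteq\omega\subseteq E$ with $\odd(\eta)=A$, and has weight
\[
(p/2)^{|\omega|}(1-p)^{|E\setminus\omega|}.
\]
This is the model of \cite{FGW23} with the odd vertices prescribed rather than weighted by external fields.
The version with sources also appears in \cite{ADTW19}.
Let $\mathcal F_A$ be the increasing event that every cluster of $\omega$ contains an even number of sources.

\begin{lemma}\label{lem:marginals}
In the grand model, $\eta\sim\ell_G^A$ and $\omega\sim\phi_G(\cdot\mid\mathcal F_A)$. Given $\omega$, the set $\eta$ is uniform on a coset of $\cZ(\omega)$.
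\end{lemma}

\begin{proof}
Summing over $\omega$ gives $(p/2)^{|\eta|}(1-p/2)^{|E\setminus\eta|}\propto x^{|\eta|}$.
For fixed $\omega$, the weight does not depend on $\eta$.
The allowed $\eta$ form a coset of $\cZ(\omega)$ if $\mathcal F_A$ holds, and there are none otherwise.
Finally, $|\cZ(\omega)|=2^{|\omega|-|V|+\kappa(\omega)}$.
\end{proof}

For $k\ge10$, call a vertex $z$ \emph{$k$-good} if $\omega$ satisfies $\cU_k(z)$.

\begin{lemma}\label{lem:good}
If $G$ contains all edges of $\La_{2k}(z)$, then $z$ is $k$-good with probability at least $1-Ce^{-ck}$, uniformly in $G$ and $A$.
\end{lemma}

\begin{proof}
Let $S$ be a $2L_0$-slab in $G$.
Given the other edges, $\omega[S]$ follows a random cluster measure conditioned on an increasing event, so it dominates $\phi^0_S$.
Two points of $S$ that differ in one coordinate lie in a common copy, inside $S$, of the set in Theorem~\ref{thm:bod}.
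By the FKG inequality, any two points of $S$ are connected with probability at least $c^{2d}$.
Now apply Lemma~\ref{lem:slab}.
\end{proof}

For a $k$-good vertex $z$, let $\Gamma(z)$ be the cluster of $\omega[\La_{2k}(z)]$ that contains the paths in the definition of $\cU_k(z)$.
Two facts are immediate from that definition.
\begin{enumerate}
\item[(G1)] If $z$ is good and connected to $\partial\La_k(z)$, then $z\in\Gamma(z)$.
\item[(G2)] If $z,z'$ are adjacent and good, then $\Gamma(z)\cap\Gamma(z')\ne\varnothing$.
\end{enumerate}

These let us push lattice paths into $\omega$.
For good $z$ choose $\pi(z)\in\Gamma(z)$, with $\pi(z)=z$ if possible.
Let $e=\{u,v\}$ be an edge of $\Z^d$ with good endpoints.
Put $\rho(e)=\{e\}$ if $e\in\omega$ and $\pi$ fixes $u$ and $v$.
Otherwise let $\rho(e)$ be a path of $\omega$ from $\pi(u)$ to $\pi(v)$ inside $\La_{2k}(u)\cup\La_{2k}(v)$.
Extend $\rho$ linearly.
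It maps even sets to even subsets of $\omega$.

\subsection{Proof of the approximation}\label{sec:approxproof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
Let $k=\lfloor r/12\rfloor$. By enlarging $C$, we may assume $k\ge10$.
Given $\tilde\omega_k$, choose independent uniform elements $\gamma_z\in\cZ(\tilde\omega_k[\La_{2k+1}(z)])$, and put $\tilde\eta=\sum_z\gamma_z$.
This set has range $5k+2\le r$.

Let $R'=N_{5k}(R)$ and let $(\eta,\omega)$ follow the grand model.
We show that $\omega[R']$ is close in law to $\tilde\omega_k[R']$, and that with high probability $\eta[R]$ is obtained from it by the same rule as $\tilde\eta[R]$.

\smallskip\noindent\textbf{Step 1.} (\emph{The sources do not affect $\omega[R']$.})
Suppose that all vertices of $\Sigma=\partial N_{10k}(R)$ are good.
This event does not involve the edges of $N_{7k}(R)$.
Consider an open path between two sources that enters $N_{7k}(R)$.
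By (G1) and (G2), its first and last vertices on $\Sigma$ are connected inside $N_{2k}(\Sigma)$.
So $\mathcal F_A$ does not depend on the edges of $N_{7k}(R)$.
Given all other edges, these edges therefore follow a random cluster measure with some boundary condition.
By Lemma~\ref{lem:good} and \eqref{eq:cftp}, the laws of $\omega[R']$ and $\tilde\omega_k[R']$ are within distance $C|R|e^{-ck}$.

\smallskip\noindent\textbf{Step 2.} (\emph{The sources do not affect $\eta[R]$ given $\omega$.})
From now on suppose that all vertices of $R'$ are good, which fails with probability at most $C|R|e^{-ck}$.
Let $\Sigma'=\partial N_{3k}(R)$.
Decompose $\eta$ into cycles and paths between sources, and cut these at their visits to $\Sigma'$.
Every part that meets $R$ lies in $N_{3k}(R)$, and is a cycle or has both ends on $\Sigma'$.
In the second case, (G1) and (G2) let us close it by a path of $\omega$ in $N_{2k}(\Sigma')$, which avoids $R$.
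Thus $\eta$ agrees on $R$ with an element of $\cZ(\omega[R'])$.
By Lemma~\ref{lem:marginals}, $\eta[R]$ is uniform on the restriction of $\cZ(\omega[R'])$ to $R$.

\smallskip\noindent\textbf{Step 3.} (\emph{Short cycles generate.})
We claim that $\cZ(\omega[R'])\subseteq\sum_{z\in R'}\cZ(\omega[\La_{2k+1}(z)])$.
Let $\gamma$ be a cycle of $\omega[R']$ that lies in none of these boxes.
By (G1), $\pi$ fixes all its vertices, so $\gamma=\rho(\gamma)$.
Write $\gamma$ as a sum of unit squares of $R'$.
The image of each square under $\rho$ is an even subset of $\omega[\La_{2k+1}(z)]$, where $z$ is a corner of the square. This proves the claim.

Only the terms with $z\in N_{2k+1}(R)$ affect $R$, and these terms lie in $\cZ(\omega[R'])$.
So $\eta[R]$ is uniform on the restriction to $R$ of $\sum_{z\in N_{2k+1}(R)}\cZ(\omega[\La_{2k+1}(z)])$.
The same holds for $\tilde\eta[R]$ with $\tilde\omega_k$ in place of $\omega$, and Step~1 finishes the proof.
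\end{proof}

\subsection{The toggling symmetry}
Take a subsequential limit of the sourceless grand model on large boxes, and complement $\eta$ if $x>1$.
For every $x_c<x<1/x_c$ this gives a pair $(\eta^\circ,\omega)$ on $\Z^d$ with $\eta^\circ\sim\ell_x$, for which the bound of Lemma~\ref{lem:good} holds. By Lemma~\ref{lem:marginals}, it has the following symmetry.
\begin{enumerate}
\item[(T)] For each finite even set $\gamma$, the map $(\eta^\circ,\omega)\mapsto(\eta^\circ+\gamma,\omega)$ preserves the law restricted to the event $\gamma\subseteq\omega$.
\end{enumerate}

\section{A monotone family of models}\label{sec:monotone}

From now on, fix $x_c<x<1/x_c$.
Given a large scale $n$, we always write
\[
r=\lceil(\log n)^{5/4}\rceil .
\]
Then $e^{-cr}$ is negligible, while $\exp(Cr^{3/4})=n^{o(1)}$.

\subsection{Sprinkling cubes}
A \emph{cube} is the subgraph induced by $z+\{0,1\}^d$, where the coordinates of $z$ are all even or all odd.
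Each edge of $\Z^d$ lies in exactly one cube, and each vertex in exactly two.

Let $\Sym$ be the group of lattice symmetries that preserve the family of cubes.
It contains the coordinate permutations, the translations by $2\Z^d$ and the reflections $y_i\mapsto1-y_i$.
Hence it is transitive on vertices, and every lattice symmetry becomes an element of $\Sym$ after a shift by at most one in each coordinate.

Call an edge set of a cube \emph{full} if it connects all vertices of the cube.
The next lemma says that cubes are collapsible in the sense of Catlin \cite{Cat88}.
It is false for $d=2$, and is proved in Appendix~\ref{app:comb}.

\begin{lemma}\label{lem:cube}
For every set $A$ of an even number of vertices of a cube, there is a full edge set $F$ with $\odd(F)=A$.
\end{lemma}

Let $\mu^A$ be the loop $O(1)$ measure on a cube with sources $A$.
Put $\eps_0=\frac12\min_A\mu^A(\text{full})>0$, and define probability measures $\nu^A$ by
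\[
\mu^A=\eps_0\,\mu^A(\cdot\mid\text{full})+(1-\eps_0)\,\nu^A.
\]
For each cube $Q$ let $A_Q=\odd(\eta^\circ\cap Q)$.
Using fresh independent randomness, sample $\zeta_Q\sim\nu^{A_Q}$, $\chi_Q\sim\mu^{A_Q}(\cdot\mid\text{full})$, and $t_Q$ uniform on $[0,1]$.
We call $(\zeta_Q,\chi_Q,t_Q)$ the \emph{state} of $Q$. Define
\[
\zeta=\bigcup_Q\zeta_Q,\qquad
\zeta^\eps=\zeta\cup\bigcup_{Q:\,t_Q\le\eps}Q,\qquad
\eta=\bigcup_{Q:\,t_Q\le\eps_0}\chi_Q\ \cup\bigcup_{Q:\,t_Q>\eps_0}\zeta_Q .
\]
The set $\zeta$ is even and independent of $t=(t_Q)$, and the joint law is $\Sym$-invariant.
Given all the $A_Q$, the sets $\eta^\circ\cap Q$ are independent with laws $\mu^{A_Q}$. Therefore
\begin{equation}\label{eq:same}
\eta\sim\ell_x,\quad\text{and $\eta$ and $\zeta^{\eps_0}$ have the same connections inside each cube.}
\end{equation}
The states are obtained from $\eta^\circ$ cube by cube, so Proposition~\ref{prop:approx} gives the following for every box $R$ and $s\ge1$.
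\begin{enumerate}
\item[(M)] Conditioning on the states of all cubes not contained in $N_s(R)$ changes the law of the states of the cubes meeting $R$ by at most $C|R|e^{-cs}$ in total variation.
\item[(F)] There is a family $(\tilde\zeta^\eps)_\eps$ of range $r$, built from one set of variables $(X_z)$, whose law on $\La_{2n}$ is at negligible distance from that of $(\zeta^\eps)_\eps$.
\end{enumerate}
We write $\theta_m(\eps)=\Pr[0\conn\partial\La_m\text{ in }\zeta^\eps]$, with $\theta_0=1$.

\subsection{Toggling along a prescribed path}
Let $n$ be a large multiple of $20$, and let $\Pi=[0,3n]\times[0,n]\times\{0\}^{d-2}$.
We call the second coordinate the \emph{height}.
Let $P$ be a self-avoiding path in $\Pi$ from height $0$ to height $n$.
Close it to a cycle $\hat P$ in the same plane: go straight up to height $2n$, across to $y_1=7n$, down to height $-n$, back across, and straight up.

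Let $\Arm(P)$ be the event that some $v\in N_r(P)$ of height in $[n/4,3n/4]$ is connected in $\zeta$ to $\partial\La_{n/10}(v)$.
Let $\Good$ be the event that all vertices of $\La_{7n}$ are $\lfloor r/3\rfloor$-good.
Its complement has negligible probability.

\begin{lemma}\label{lem:toggle}
Let $\cH$ be an event determined by $t$, by independent auxiliary randomness, and by the $\zeta$-states of the edges that have an endpoint outside $N_r(\hat P)$. Then
\[
\Pr[\cH\cap\Good]\le2\Pr[\cH\cap\Arm(P)].
\]
\end{lemma}

\begin{proof}
On $\Good$, let $\gamma=\rho(\hat P)\subseteq\omega$.
Let $\zeta'$ be built from $\eta^\circ+\gamma$ with the same randomness as $\zeta$.
The difference $\Delta=\zeta+\zeta'$ is supported on the cubes containing an edge of $\gamma$, and these lie in $N_r(\hat P)$.
By (T), toggling $\gamma$ is a measure-preserving involution of $\cH\cap\Good$.
So it suffices to show that $\zeta$ or $\zeta'$ satisfies $\Arm(P)$.

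Let $W$ be the set of edges from height $n/2$ to height $n/2+1$ in the half-space $y_1\le5n$.
Every finite edge set $F$ in this half-space satisfies
\begin{equation}\label{eq:flux}
|F\cap W|\equiv|\odd(F)\cap\{y_2>n/2\}|\pmod2 .
\end{equation}
Hence $\rho(P)$ has an odd number of edges in $W$, and $\rho(\hat P+P)$ has none.
Each cube $Q$ containing an edge of $\gamma$ lies in the half-space or has no edge in $W$, and satisfies $\odd(\Delta\cap Q)=\odd(\gamma\cap Q)$.
So $|\Delta\cap W|\equiv|\gamma\cap W|$ is odd.

Suppose that neither $\zeta$ nor $\zeta'$ satisfies $\Arm(P)$.
Let $D$ be the set of vertices of $\Delta$ in $N_r(P)$ with height in $[n/4,3n/4]$.
Let $H$ and $H'$ be the unions of the clusters of $\zeta$ and of $\zeta'$ that meet $D$.
These clusters are even and have diameter less than $n/5$.
By \eqref{eq:flux}, $|H\cap W|$ and $|H'\cap W|$ are even.

An edge of $\Delta\cap W$ has its endpoints in $D$, so it lies in exactly one of $H,H'$.
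Now let $e\in(W\setminus\Delta)\cap H$, and follow a path of $\zeta$ from $e$ until it first meets a vertex of $\Delta$.
This path lies in $\zeta'$ too.
Its last vertex is within distance $n/5$ of $e$, so it belongs to $D$.
Thus $e\in H'$, and the converse holds by symmetry.
So $(H+H')\cap W=\Delta\cap W$, which contradicts the parities above.
\end{proof}

Taking $P$ straight and $\cH$ trivial gives $n(2r+1)^{d-1}\theta_{n/10}(0)\ge1/3$.
In particular,
\begin{equation}\label{eq:poly}
\theta_m(0)\ge m^{-2}\qquad\text{for all large }m.
\end{equation}

\subsection{Bridging nearby clusters}
Fix $\eps_1\in(0,\eps_0)$.
Let $U$ be a box, let $A,A',A''\subseteq U$, and let $\eps\in[\eps_1,\eps_0]$.
In the next lemma, clusters and connections refer to $\zeta^\eps[U]$ unless stated otherwise.
Let $\Near(z)$ be the event that $A\nconn A'$, while both $A$ and $A'$ are connected to $\La_{3r}(z)$.
Let $\cE$ be the event that $A\conn A''$ in $\zeta^{\eps_1}[U]$; it is trivial if $A''=A\neq\varnothing$.

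\begin{lemma}\label{lem:bridge}
Uniformly in $U,A,A',A''$ and $\eps$,
\[
\sum_{z:\,\La_{6r}(z)\subseteq U}\Pr[\cE\cap\Near(z)]\le n^{o(1)}\,\frac{d}{d\eps}\Pr[\cE,\ A\conn A'].
\]
\end{lemma}

\begin{proof}
Call a cube \emph{pivotal} if $A\nconn A'$ but adding the cube connects them.
By Russo's formula, the derivative equals $(1-\eps)^{-1}\sum_Q\Pr[\cE,\ Q\text{ pivotal}]$.
So it is enough to show, for each $z$, that
\begin{equation}\label{eq:bridge}
\Pr[\cE\cap\Near(z)]\le\exp(Cr^{3/4})\sum_{Q\cap\La_{6r}(z)\ne\varnothing}\Pr[\cE,\ Q\text{ pivotal}].
\end{equation}
Put $w=\lfloor r^{3/4}\rfloor$ and $g=\lfloor r^{1/2}\rfloor$.

\smallskip\noindent\textbf{Step 1.} (\emph{A chain of blocks.})
The last part of a path from $0$ to $\partial\La_w$ crosses one half of $\La_w$.
By \eqref{eq:poly}, there are a box $R$ congruent to $[0,w]\times[-w,w]^{d-1}$, and points $a,b$ on its two faces at distance $w$, such that $\Pr[a\conn b\text{ in }\zeta[R]]\ge w^{-3d}$.
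A \emph{block} is an image of $(R,a,b)$ under $\Sym$.

Given $u,u'\in\La_{3r}(z)$, join them by at most $d$ segments in distinct coordinate directions.
On each segment, leave the first and last $5w$ steps empty.
Fill the rest with as many pairs of blocks as fit, leaving gaps of length $g$ along the segment.
The first block of a pair is entered at a marked point on the segment.
The second is its mirror image in the middle of the gap, so it is entered opposite the exit of the first, and left on the segment.
Shift each block by at most one in each coordinate, as required by $\Sym$.

All blocks lie within distance $2w+1$ of their segment, so blocks on different segments are at distance at least $2w$.
We obtain boxes $R_1,\dots,R_J$, with entries $a_j$ and exits $b_j$, such that $J\le Cr^{1/4}$ and the boxes $R_j^+=N_{g/5}(R_j)$ are disjoint subsets of $\La_{6r}(z)$.
With $b_0=u$ and $a_{J+1}=u'$, we have $\sum_{j=0}^J\|b_j-a_{j+1}\|_1\le Cr^{3/4}$.
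Put $R_0^+=\{u\}$ and $R_{J+1}^+=\{u'\}$.

\smallskip\noindent\textbf{Step 2.} (\emph{Crossing the blocks.})
Let $K,K'$ be possible values, on $\Near(z)$, of the vertex sets connected to $A$ and to $A'$.
The event $\cH$ that these values occur and $\cE$ holds is determined by $t$ and by the $\zeta$-edges touching $K\cup K'$.
Choose $u\in K$ and $u'\in K'$ in $\La_{3r}(z)$, and build the chain.
Let $i$ be the largest index for which $R_i^+$ meets $K$, say at $v$.
Let $i'\ge i$ be the smallest index for which $R_{i'}^+$ meets $K'$, say at $v'$.

For $i<j<i'$, the box $R_j^+$ avoids $K\cup K'$.
Apply (M) to these boxes one after another.
Given $\cH$, all the connections $a_j\conn b_j$ in $\zeta[R_j]$ with $i<j<i'$ occur with probability at least $(w^{-3d}/2)^J\ge\exp(-r^{3/4})$.

If $i=i'$, take a shortest lattice path from $v$ to $v'$.
Otherwise take shortest lattice paths from $v$ to $b_i$, from $b_j$ to $a_{j+1}$ for $i\le j<i'$, and from $a_{i'}$ to $v'$.
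Let $T$ list the cubes containing their edges.
Then $|T|\le Cr^{3/4}$, and when the blocks are crossed, adding $T$ connects $A$ to $A'$.
The list depends only on $(u,u',i,i',v,v')$, so there are at most $r^C$ possible lists.
Summing over $K,K'$ gives
\[
\Pr[\cE\cap\Near(z)]\le\exp(r^{3/4})\sum_T\Pr[\cE,\ A\nconn A',\ \text{adding $T$ connects them}].
\]

\noindent\textbf{Step 3.} (\emph{Creating a pivotal cube.})
Add the cubes $Q_1,Q_2,\dots$ of $T$ in order, and let $Q_l$ be the one that makes the connection.
Then the following event $\mathcal B_l$ holds: after setting $t_{Q_1},\dots,t_{Q_{l-1}}$ to $0$, the event $\cE$ holds and $Q_l$ is pivotal.
The event $\mathcal B_l$ is independent of these $l-1$ variables, so $\eps_1^{l-1}\Pr[\mathcal B_l]\le\Pr[\cE,\ Q_l\text{ pivotal}]$.
Summing over $l$ and $T$ proves \eqref{eq:bridge}.
\end{proof}

\section{Growth of large clusters}\label{sec:growth}

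Let $\mathcal C_n^\eps$ be the cluster of the origin in $\zeta^\eps[\La_n]$.
We show that a small sprinkling turns every long cluster into one of almost full dimension.

\begin{proposition}\label{prop:thick}
For all fixed $\eps\in(0,\eps_0]$ and $a<d$, the probability
\[
\Pr\big[0\conn\partial\La_n\text{ in }\zeta^{\eps/2},\ |\mathcal C_n^\eps|<n^a\big]
\]
is negligible.
\end{proposition}

The proof needs the following improvement of \eqref{eq:poly}, which we establish first.

\begin{lemma}\label{lem:dense}
For every fixed $\eps\in(0,\eps_0]$, we have $\theta_m(\eps)\ge m^{-o(1)}$.
\end{lemma}

\subsection{The one-arm probability}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
Suppose that $\theta_m(\eps)\le m^{-\alpha}$ for some $\alpha\in(0,1)$ and infinitely many $m$.
For such an $m$, let $n=m^2$ and $s\in[\eps/2,\eps]$.
Let $f$ be the indicator that $0\conn\partial\La_n$ in the approximation $\tilde\zeta^s$ from (F).
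It is a function of $(X_z)_{z\in\La_{n+r}}$.

For $1\le j\le n$, we can compute $f$ by exploring the clusters of $\tilde\zeta^s[\La_n]$ that meet $\partial\La_j$.
This reads $X_z$ only if some vertex of $\La_r(z)\cap\La_n$ is connected to $\partial\La_j$.
Averaged over $j$, the probability of reading $X_z$ is at most
\[
(2r+1)^d\Big(\frac2n\sum_{i=0}^n\theta_i(s)+\text{negligible}\Big)\le m^{-\alpha+o(1)} .
\]

Resampling $X_z$ changes only edges inside $\La_r(z)$.
If it changes $f$, then the configuration with $f=0$ satisfies $\Near(z)$ for $U=\La_{2n}$, $A=\{0\}$ and $A'=U\setminus\La_{n-1}$.
By (F) and Lemma~\ref{lem:bridge},
\[
\sum_z\mathrm{Inf}_z(f)\le n^{o(1)}\theta_n'(s)+\text{negligible}.
\]
Also $n^{-2}\le\theta_n(s)\le1/2$, by \eqref{eq:poly} and our assumption.
Theorem~\ref{thm:osss} now gives $\theta_n'(s)\ge m^{\alpha/2}\theta_n(s)$ for large $m$.
Integrating yields $\theta_n(\eps)\ge n^{-2}\exp(\eps m^{\alpha/2}/2)>1$, a contradiction.
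\end{proof}

\subsection{Volume growth via sumsets}
A \emph{ghost set} $\gh$ of density $h$ contains each vertex with probability $h$, independently of everything else.

\begin{proof}[Proof of Proposition~\ref{prop:thick}]
The claim is trivial for $a\le1$.
Assume that it holds for some $a\in[1,d)$ and all $\eps$, and put $b=a+(d-a)/(2d)$.
We prove it for every $a'\in(a,b)$ and all $\eps$.
Iterating this step reaches every exponent below $d$.

Fix $\eps$ and $a'$, and let $\alpha=(b-a')/3$.
By the hypothesis and Lemma~\ref{lem:dense}, uniformly in $s\in[\eps/2,\eps]$,
\begin{equation}\label{eq:vol}
\Pr[|\mathcal C_m^s|\ge m^a]\ge m^{-o(1)} .
\end{equation}
Let $U=\La_n$, let $\gh$ have density $h=n^{-a'}$, and let $\cE$ be the event that $0\conn\partial\La_n$ in $\zeta^{\eps/2}$.
We bound
\[
f(s)=\Pr[\cE,\ \mathcal C_n^s\cap\gh=\varnothing].
\]

\noindent\textbf{Step 1.} (\emph{A fixed set has many useful neighbours.})
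Let $K\subseteq U$ be a deterministic connected set that contains $0$, meets $\partial\La_n$, and has $|K|\le n^{a'}\log^2n$.
Put $O=N_{2r}(K)$.
Let $M(K)$ count the vertices of $\La_{n/2}\setminus O$ that have a neighbour in $O$ and are connected to $\gh$ in $\zeta^s[U\setminus O]$.
We claim that, for large $n$,
\begin{equation}\label{eq:touch}
\Ex M(K)\ge n^{2\alpha}.
\end{equation}

Let $m=\lfloor n/10\rfloor$ and $V=\lceil\lfloor m/2\rfloor^a\rceil$.
Let $\lambda\subseteq K$ be a path from $0$ to $\partial\La_m$ inside $\La_m$.
Take a copy $\xi$ of $\zeta^s$.
In each cluster of $\xi[\La_m]$ with at least $V$ vertices, choose disjoint connected \emph{pieces} of size between $V$ and $2dV$ that cover at least half of it.
To do so, repeatedly remove from a rooted spanning tree a minimal subtree of descendants with at least $V$ vertices.
By \eqref{eq:vol}, the expected total size of the pieces is at least $n^{d-o(1)}$.

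Independently choose a uniform signed permutation $g$ and a uniform $\tau\in\La_{2m}$.
Let $\sigma\in\Sym$ differ from $y\mapsto gy+\tau$ by a shift of length at most one.
Then $\sigma\xi$ has the law of $\zeta^s$, and we compute $M(K)$ in $\sigma\xi$.

Say that a piece $Y$ \emph{hits} if $\tau\in\lambda-gY$.
In that case $\sigma Y$ meets $O$ and lies in $\La_{n/2}$.
By Lemma~\ref{lem:sumset}, a given piece hits with probability at least $cn^{-d}n^{1/2}V^{1-1/(2d)}\ge cn^{b-d}$.
So the expected total size of the hitting pieces is at least $n^{b-o(1)}$.

If $Y$ hits and $\sigma Y\setminus O$ contains a ghost, follow a path in $\sigma Y$ from the ghost towards $O$.
The last vertex before $O$ is counted by $M(K)$, and different pieces give different vertices.
Since $2dVh\le1$, such a ghost exists with probability at least $h|\sigma Y\setminus O|/2$. Therefore
\[
\Ex M(K)\ge\frac h2\big(n^{b-o(1)}-|O|\big)\ge n^{3\alpha-o(1)},
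\]
which proves \eqref{eq:touch}.

\smallskip\noindent\textbf{Step 2.} (\emph{A differential inequality.})
Take $A=\{0\}$ and $A'=\gh\cap U$ in the definition of $\Near$.
On the event $\cH_K=\cE\cap\{\mathcal C_n^s=K,\ K\cap\gh=\varnothing\}$, every vertex $z$ counted by $M(K)$ satisfies $\Near(z)$.

Pass to the approximation in (F), and include the ghost mark of $z$ in $X_z$.
There $\cH_K$ depends on the variables in $N_r(K)$, and $M(K)$ depends on those in $N_r(U\setminus O)$.
These two sets are disjoint, so $\cH_K$ and $M(K)$ are independent.
Moreover, the probability that $\mathcal C_n^s$ has more than $n^{a'}\log^2n$ vertices and no ghost is at most $e^{-\log^2n}$.
Summing over $K$, using \eqref{eq:touch}, and returning to $\zeta^s$, we get
\[
\sum_{z\in\La_{n/2}}\Pr[\cE\cap\Near(z)]\ge\tfrac12n^{2\alpha}\big(f(s)-\delta_n\big),
\]
where $\delta_n$ is negligible and does not depend on $s$.

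Apply Lemma~\ref{lem:bridge} conditionally on $\gh$, with $\eps_1=\eps/2$.
Since $f$ is non-increasing, it gives $-f'(s)\ge n^\alpha(f(s)-\delta_n)$ for large $n$.
Hence $f(\eps)\le e^{-\eps n^\alpha/2}+\delta_n$.
A set of fewer than $n^{a'}$ vertices has no ghost with probability at least $1/4$.
So $\Pr[\cE,\ |\mathcal C_n^\eps|<n^{a'}]\le4f(\eps)$ is negligible.
\end{proof}

\section{Local uniqueness for the loop $O(1)$ model}\label{sec:unique}

The results of the previous sections combine to give the following.

\begin{proposition}\label{prop:slab}
For $x_c<x<1/x_c$, the measure $\ell_x$ has the $(L,c_0)$-slab property in $\Z^d$ for some $L,c_0>0$.
\end{proposition}

We first deduce the main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Proposition~\ref{prop:slab} and Lemma~\ref{lem:slab} give the bound on $\cU_n(0)$ under $\ell_x$.
Proposition~\ref{prop:approx}, with $R=\La_{2n}$ and range $n$, transfers it to $\ell_G^A$.

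Suppose that $\cU_m(0)$ holds for all $m\ge n$.
Then the long paths at consecutive scales are connected, so they lie in one infinite cluster.
This cluster contains every open path of diameter at least $m/10$ in $\La_m$, for every $m\ge n$.
The Borel--Cantelli lemma gives existence and uniqueness of the infinite cluster, and a union bound over $m$ gives the bound on the diameter.

For the volume, fix a large multiple $k$ of $10$.
Call a site $z$ of the lattice $(k/10)\Z^d$ \emph{bad} if $\cU_k(z)$ fails.
By the first part, any $m$ sites are all bad with probability at most $\delta^m$, where $\delta\to0$ as $k\to\infty$.
Suppose that $n\le|\mathcal C|<\infty$ with $n$ large, and let $\hat{\mathcal C}$ be the connected set of sites $z$ for which $\mathcal C$ meets $\La_{k/2}(z)$.
If $z\in\hat{\mathcal C}$ and a neighbour $z'$ are both not bad, then $\mathcal C$ contains the long path of $\La_{k/2}(z')$, so $z'\in\hat{\mathcal C}$.
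Thus every site of the outer boundary of $\hat{\mathcal C}$ is bad or has a bad neighbour.
This boundary is $*$-connected \cite{Tim13}, surrounds the origin, and has at least $cn^{(d-1)/d}$ sites by isoperimetry.
There are at most $C^m$ such sets of size $m$, with $C$ depending only on $d$. A union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
The range $x_c<x<1/x_c$ is covered by Theorem~\ref{thm:sharp}.
For $x\le x_c$, Lemma~\ref{lem:marginals} on the torus shows that $\ell_x$ is dominated by the wired random cluster measure with $p\le p_c$.
That measure has no infinite cluster \cite{ADS15}.

For $x\ge1/x_c$, the closed edges form a loop $O(1)$ model with weight $1/x\le x_c$.
They are dominated by a random cluster measure with $p\le p_c$, and hence by Bernoulli percolation of density $p_c$.
The infrared bound \cite{FSS76} gives $\beta_c<0.26$ for all $d\ge3$, so $p_c<1/2$.
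The open edges therefore dominate Bernoulli percolation of density above $1/2$, which percolates already in a plane \cite{Kes80}.
\end{proof}

\begin{remark}\label{rem:union}
Adding a deterministic set of edges preserves the slab property, with the same constants.
So the bound on $\cU_n(0)$ holds for the union of $\eta$ with any independent edge set.
Traces of single and double random currents are of this form \cite{ADTW19}.
For double currents, sharpness was proved in \cite{GPPS26} by a different method.
\end{remark}

It remains to prove Proposition~\ref{prop:slab}.

\subsection{A finite-size criterion}
Let $n$ be a large multiple of $20$, let $\gh$ be a ghost set of density $h=n^{-5/2}$, and let $U=\La_{10n}$.
Call a vertex $v$ \emph{attached} if it is connected to $\gh$ in $\zeta^{\eps_0/2}[\La_{5n}(v)]$.
Call $z$ \emph{covered} if $\La_r(z)$ contains an attached vertex.

\begin{lemma}\label{lem:cross}
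Except with negligible probability, a $*$-path of covered vertices crosses the rectangle $\Pi$ in the long direction.
\end{lemma}

\begin{proof}
Let $B=[-n,4n]\times[0,n]\times[-n,n]^{d-2}$, and let $\mathcal K$ be the set of vertices connected to $\gh$ in $\zeta^{\eps_0/2}[B]$.
All of them are attached.
Let $\mathcal D$ be the event that some $v\notin\mathcal K$ with $\La_{n/10}(v)\subseteq B$ is connected in $\zeta$ to $\partial\La_{n/10}(v)$.
By Proposition~\ref{prop:thick}, except with negligible probability, the cluster in $\zeta^{\eps_0/2}[B]$ of every vertex with such a connection has at least $(n/10)^{11/4}$ vertices.
A cluster of this size misses $\gh$ with negligible probability.
So $\Pr[\mathcal D]$ is negligible.

If there is no crossing, then by planar duality $\Pi$ contains a path $P$ from height $0$ to height $n$ with $N_r(P)\cap\mathcal K=\varnothing$.
For each value $K$ of $\mathcal K$ that admits such a path, fix one.
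Since $K\subseteq B$ and the rest of $\hat P$ leads straight away from $B$ and then stays at distance $n$, we also have $N_r(\hat P)\cap K=\varnothing$.
The event $\{\mathcal K=K\}$ is determined by $t$, $\gh$ and the $\zeta$-edges touching $K$.
So Lemma~\ref{lem:toggle} gives
\[
\Pr[\mathcal K=K,\ \Good]\le2\Pr[\mathcal K=K,\ \Arm(P)]\le2\Pr[\mathcal K=K,\ \mathcal D].
\]
Summing over $K$ bounds the probability of no crossing by $\Pr[\Good^c]+2\Pr[\mathcal D]$.
\end{proof}

Say that there is an \emph{$\eps$-contact} at $z$ if two different clusters of $\zeta^\eps[U]$, each containing a ghost, meet $\La_{3r}(z)$.

\begin{lemma}\label{lem:contact}
There are $\eps\in[\eps_0/2,\eps_0]$ and $s\in2\Z^{d-2}\cap[-n,n]^{d-2}$ such that the probability of an $\eps$-contact somewhere in $[0,3n]^2\times\{s\}$ is at most $n^{-1/2+o(1)}$.
\end{lemma}

\begin{proof}
Condition on $\gh$, and list the ghosts in $U$ as $g_1,g_2,\dots$.
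The number of clusters containing a ghost is $I(\eps)=\sum_i\mathbb{I}[g_i\nconn\{g_j:j<i\}]$.
Given a contact at $z$, take the first ghost of each of the two clusters, and let $g_i$ be the later one.
Then $\Near(z)$ holds for $A=\{g_i\}$ and $A'=\{g_j:j<i\}$.
Summing Lemma~\ref{lem:bridge} over $i$ and averaging over $\gh$ gives
\[
\sum_{z\in\La_{3n}}\Pr[\eps\text{-contact at }z]\le-n^{o(1)}\frac{d}{d\eps}\Ex I(\eps).
\]
Since $0\le\Ex I\le h|U|$, the left side is at most $n^{d-5/2+o(1)}$ for some $\eps\in[\eps_0/2,\eps_0]$.
There are at least $n^{d-2}$ choices of $s$, and we take the best one.
\end{proof}

Fix such $\eps$ and $s$. Consider the event that
\begin{itemize}
\item $[0,3n]\times[0,n]\times\{s\}$ and $[0,n]\times[0,3n]\times\{s\}$ are both crossed in the long direction by $*$-paths of covered vertices; and
\item there is no $\eps$-contact in $[0,3n]^2\times\{s\}$.
\end{itemize}
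Let $\cW(0)$ be its translate by $(0,0,-s)$, and let $\cW(y)$ be the translate of $\cW(0)$ by $y\in2\Z^d$.
This event depends only on the ghosts in $\La_{11n}(y)$ and the cubes meeting that box.
By Lemmas~\ref{lem:cross} and~\ref{lem:contact} and $\Sym$-invariance, $\Pr[\cW(y)]\to1$ as $n\to\infty$.

\begin{lemma}\label{lem:glue}
Let $y_0,\dots,y_l$ be a nearest-neighbour path in a planar grid $y_0+(2n\Z)^2\times\{0\}^{d-2}$, and suppose that all $\cW(y_j)$ hold.
Then $\La_{4n}(y_0)\conn\La_{4n}(y_l)$ in $\zeta^{\eps_0}$, inside $\bigcup_j\La_{11n}(y_j)$.
\end{lemma}

\begin{proof}
A horizontal and a vertical $*$-crossing of the same square come within distance one.
So the crossings given by the events $\cW(y_j)$ form a $*$-connected set of covered vertices.
Let $z,z'$ be two of them at distance at most one, with $z$ on a crossing for $y_j$.
The attached vertices in $\La_r(z)\cup\La_r(z')$ lie in $\La_{3r}(z)$, and are connected to ghosts inside the corresponding translate of $U$.
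There is no contact at $z$, so they are connected to each other inside that translate.
Chaining these connections proves the lemma.
\end{proof}

\subsection{Connections in slabs}

\begin{proof}[Proof of Proposition~\ref{prop:slab}]
Fix a large $n$ and put $L=30n$.
Let $S$ be an $L$-slab and let $u,v$ lie in its core.
Condition throughout on the states of all cubes not contained in $S$.
These determine $\eta$ on all edges not contained in $S$.

Choose a cubical $(d-1)$-dimensional grid of spacing $2n$ in $S\cap2\Z^d$, parallel to the large faces of $S$.
We can arrange that its sites are at distance at least $14n$ from $\partial S$, and that every point of $S$ is within $20n$ of a site.
Take sites $y^{(0)},\dots,y^{(d-1)}$, the first within $20n$ of $u$ and the last within $20n$ of $v$, such that consecutive ones differ in at most one coordinate.
Since $d-1\ge2$, each consecutive pair lies in a two-dimensional square subgrid.

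In such a subgrid, call $y$ \emph{bad} if $\cW(y)$ fails, where the coordinates are permuted to match the plane.
By (M), given everything outside $\La_{12n}(y)$, the site $y$ is bad with probability at most $\delta$, where $\delta\to0$ as $n\to\infty$.
Hence any $m$ sites of the subgrid are all bad with probability at most $\delta^{m/169}$.

If two sites of a square grid are not joined by a path avoiding bad sites, then they are separated by a $*$-connected set of bad sites.
If this set has $m$ elements, then it is within $m$ grid steps of one of the two sites.
There are at most $C^m$ such sets, with $C$ absolute.
So for large $n$, with probability at least $1/2$, all $d-1$ consecutive pairs are joined by paths without bad sites.
By Lemma~\ref{lem:glue}, the boxes $\La_{4n}(y^{(j)})$ are then consecutively connected in $\zeta^{\eps_0}$, using only cubes contained in $S$.

Now consider the cubes that meet these boxes, together with shortest chains of cubes in $S$ from $u$ to $y^{(0)}$ and from $v$ to $y^{(d-1)}$.
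The chains exist because one of the two cubes at any core vertex is contained in $S$.
The number of all these cubes is at most a constant $C_n$ that does not depend on $S$.
Their variables $t_Q$ are independent of $\zeta$ and of the conditioning, and lowering them only adds edges.
So $u$ and $v$ are connected in $\zeta^{\eps_0}$ through cubes contained in $S$ with probability at least $\eps_0^{C_n}/2$.
By \eqref{eq:same}, the same holds in $\eta$.
\end{proof}

\appendix

\section{Proof of the slab criterion}\label{app:slab}

\begin{proof}[Proof of Lemma~\ref{lem:slab}]
We may assume $z=0$ and $n\ge100L$.
The box $\La_{n/2}$ contains $cn$ disjoint $L$-slabs whose cores have diameter at least $n/2$.
Revealing them one at a time gives the first part of $\cU_n(0)$, except with probability $e^{-cn}$.

In the same way, using slabs orthogonal to $e_1$, we find a path $P_1$ in $\La_{n+L}$ whose $i$-th coordinate runs from $-n$ to $n$ for every $i\ne1$.
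We also find a path $P_2$ with this property for every $i\ne2$.

Fix a direction $i$ and an interval $[s,s+\lfloor n/10\rfloor]\subseteq[-n,n]$.
We claim that, except with probability $Ce^{-cn}$, any two paths in $\La_{n+L}$ whose $i$-th coordinates cover this interval are connected in $\La_{2n}$.

Fix $u,v\in\La_{n+L}$ with $u_i=v_i=s$, and let $s_j=s+j(L+1)$.
Let $E_j$ be the following event, in which only edges with an endpoint in $\{y_i<s_j\}$ may be used:
both $u$ and $v$ are connected to the hyperplane $\{y_i=s_j\}$ inside $\La_{n+L}$, but they are not connected to each other inside $\La_{2n}$.
Then $E_{j+1}\subseteq E_j$, and $E_j$ does not involve the edges of the slab $\La_{2n}\cap\{s_j\le y_i\le s_j+L\}$.
On $E_j$, choose vertices of the hyperplane reached from $u$ and from $v$. They lie in the core of this slab.
If they are connected in the slab, then $E_{j+1}$ fails.
So $\Pr[E_{j+1}]\le(1-c_0)\Pr[E_j]$, and a union bound over $u,v$ proves the claim.

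Take a union bound over directions and intervals.
The paths $P_1$ and $P_2$ are connected, because both cross in the third direction.
Any path in $\La_n$ of diameter at least $n/10$ covers an interval that is also covered by $P_1$ or $P_2$, so it is connected to them.
\end{proof}

\section{Proof of combinatorial lemmata}\label{app:comb}

\begin{proof}[Proof of Lemma~\ref{lem:sumset}]
Let $\Gamma=\bigcup_gg\lambda$, so that $0\in\Gamma=-\Gamma$. Then
\[
\sum_g|\lambda-gY|=\sum_g|g^{-1}\lambda-Y|\ge|\Gamma+Y|.
\]
Pl\"unnecke's inequality (see \cite{Pet12}) states that the $k$-fold sumset satisfies $|k\Gamma|\le(|\Gamma+Y|/|Y|)^k|Y|$.
We use it with $k=2d$, so it remains to prove $|2d\Gamma|\ge cm^d$.

For each $i$, some $g\lambda$ ends at a point with $i$-th coordinate $m$.
Continue it by a translate of its image under negation of all other coordinates.
This gives a lattice path from $0$ to $2me_i$ with vertices in $\Gamma+\Gamma$.
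Parametrise it continuously as $\lambda_i:[0,1]\to\mathbb R^d$.

The map $(s_1,\dots,s_d)\mapsto\sum_i\lambda_i(s_i)$ descends to a map $\mathbb R^d/\Z^d\to\mathbb R^d/2m\Z^d$.
It is homotopic to multiplication by $2m$, so it has degree one and is surjective.
Every point of its image is within distance $d/2$ of a point of $2d\Gamma$.
Comparing volumes gives $d^d|2d\Gamma|\ge(2m)^d$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cube}]
First let $d=3$, and write the vertices as binary strings.

Suppose that $A$ meets both sides of the bipartition.
By symmetry, $A$ contains $\{000,111\}$ or $\{000,100\}$.
Let $J$ be the path $100,110,010,011,001,101$ in the first case, and the path $010,110,111,011,001,101$ in the second.
In both cases the edges outside $J$ form a spanning tree, and $J$ visits every vertex outside $A$.
Choose $J'\subseteq J$ whose odd vertices are those outside $A$.
All degrees in the cube are three, so the complement of $J'$ is the required set.

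Otherwise, up to symmetry, there are three cases.
\begin{itemize}
\item If $A=\varnothing$, take a Hamiltonian cycle.
\item If $A=\{000,110\}$, take the cycle $000,100,101,111,011,001$ and the path $000,010,110$.
\item If $A=\{100,010,001,111\}$, take the cycle $010,110,111,011$ and the paths $010,000,001$ and $111,101,100$.
\end{itemize}

For $d>3$, split the cube into two cubes of dimension $d-1$.
Choose one edge between them if $A$ has an odd number of vertices in each half, and two edges otherwise.
The parities still to be met in each half form a set of even size, and induction applies.
\end{proof}

\end{document}
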